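\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}

\newcommand{\bu}{{\mathbf u}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bz}{{\mathbf z}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\Bf}{{\mathbf f}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bU}{{\mathbf U}}
\newcommand{\oB}{\overline{\mathbf B}}
\newcommand{\oJ}{\overline{\mathbf J}}
\newcommand{\oU}{\overline{\mathbf U}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BE}{{\mathbb E}}
\newcommand{\CF}{{\mathcal F}}
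\newcommand{\CH}{{\mathcal H}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{\bf On the Hall-MHD system with critical magnetic diffusion in Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Cauchy problem for the incompressible Hall-magnetohydrodynamic (Hall-MHD) system in $\R^3$ with the magnetic diffusion $\nu(-\Delta)^\alpha$. Local well-posedness is known for $\alpha>1/2$, and ill-posedness results are known for $\alpha<1/2$. We settle the remaining case $\alpha=1/2$ for data of arbitrary size. For every $s>5/2$, the system is well-posed in $H^s$ near $(\bu_0,\bB_0)$ if and only if $hs\lambda(\bB_0)<\nu$, where $h$ is the Hall coefficient and $\lambda(\bB_0)$ is the maximal Lyapunov exponent of the magnetic field lines. Moreover, there is an open set of data in which a generic datum has no $H^s$ solution on any time interval. For $\alpha<1/2$ and $s>7/2-2\alpha$, we show that non-existence is generic among all $H^s$ data.

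\vskip1pc\noindent
keywords: Hall-magnetohydrodynamic system, critical diffusion, well-posedness, ill-posedness, Lyapunov exponent
\end{abstract}

\section{Introduction}

\subsection{Model and results}
This paper is concerned with the following Hall-MHD system with fractional magnetic diffusion in $\R^3$:
\begin{equation}\label{eq:H}
\left\{\begin{aligned}
&\pd_t\bu+\bu\cdot\nabla\bu+\nabla\mathfrak p-\mu\Delta\bu=(\nabla\times\bB)\times\bB,\\
&\pd_t\bB+\nu\Lambda^{2\alpha}\bB=\nabla\times\big((\bu-h\nabla\times\bB)\times\bB\big),\\
&\dv\bu=\dv\bB=0,\qquad (\bu,\bB)|_{t=0}=(\bu_0,\bB_0).
\end{aligned}\right.
\end{equation}
The unknowns are the velocity $\bu$, the magnetic field $\bB$ and the pressure $\mathfrak p$, and $\Lambda:=(-\Delta)^{1/2}$. The viscosity $\mu\geq0$, the resistivity $\nu$ and the Hall coefficient $h>0$ are constants. We assume $\nu>0$, except that $\nu=0$ is allowed when $\alpha=0$. A derivation of the model with $\alpha=1$ can be found in \cite{ADFL}. We write $\bU=(\bu,\bB)$, and $\CH^s$ for the space of pairs of real divergence-free fields in $H^s(\R^3)$.

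The energy estimate for the Hall term loses one derivative, so it is a basic question how much diffusion is needed to solve \eqref{eq:H}. For $\alpha=1$, Chae-Degond-Liu \cite{CDL} proved local well-posedness in $H^s$ with $s>5/2$. Critical spaces were treated by Danchin-Tan \cite{DT}, and by Tan-Tsurumi-Zhang \cite{TTZ} for the stationary system. Chae-Wan-Wu \cite{CWW} obtained local well-posedness for all $\alpha>1/2$, and Dai \cite{Da} lowered the regularity in that range.

On the other side, Jeong-Oh \cite{JO1} proved ill-posedness for $\alpha<1/2$ on domains with a periodic direction, by means of degenerating wave packets. For $\nu=0$ and $s>7/2$, they also constructed data in $H^s(\R^3)$ without any $H^s$ solution \cite{JO2}. In contrast, they showed in \cite{JO3} that the non-resistive electron MHD equation is well-posed for a class of large perturbations of a uniform field.

At the critical exponent $\alpha=1/2$, the diffusion and the loss have the same order. Zhang-Zhao \cite{ZZ} proved global well-posedness for small data in $H^s$, $s>5/2$. The case of general data is recorded as an open problem in \cite{ZZ} and, more recently, by Yang-Zhu \cite{YZ}. Our aim is to solve this problem.
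\medskip

The answer depends on the magnetic field lines. For a divergence-free field $\bB\in H^s(\R^3)$ with $s>5/2$, let $\Phi_\theta$ be the flow given by $\pd_\theta\Phi_\theta=\bB\circ\Phi_\theta$ and $\Phi_0={\rm Id}$. We define the \emph{maximal Lyapunov exponent}
\begin{equation}\label{def:lambda}
\lambda(\bB):=\lim_{\theta\to+\infty}\frac1\theta\log\max_{\pm}\|D\Phi_{\pm\theta}\|_{L^\infty(\R^3)}.
\end{equation}
The limit exists by subadditivity. From $\det D\Phi_\theta=1$ and the linearized flow equation we get
\begin{equation}\label{eq:lambda}
0\leq\lambda(\bB)\leq\tfrac12\|D\bB+D\bB^\top\|_{L^\infty},\qquad \lambda(c\bB)=|c|\lambda(\bB).
\end{equation}
Also, $\lambda(\bB)\geq|\re\zeta|$ for every eigenvalue $\zeta$ of $D\bB$ at a zero of $\bB$.

\begin{thm}\label{thm:1}
Let $\alpha=1/2$ and $s>5/2$. If $\bU_*=(\bu_*,\bB_*)\in\CH^s$ satisfies
\begin{equation}\label{cdt:main}
h\,s\,\lambda(\bB_*)<\nu,
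\end{equation}
then \eqref{eq:H} is well-posed\footnote{The notions of solution and of well-posedness are given in Definition \ref{def:wp}.} in $H^s$ near $\bU_*$. Moreover, the solutions satisfy $\bB\in L^2(0,T;H^{s+1/2})$.
\end{thm}

For the converse, let $\CO_s$ be the set of $(\bu_0,\bB_0)\in\CH^s$ such that $\bB_0$ has a zero at which $D\bB_0$ is invertible and has an eigenvalue $\zeta$ with $hs|\re\zeta|>\nu$. This set is open by the implicit function theorem. It is not empty. Indeed, take $\psi\in C_c^\infty(\R^3)$ equal to $1$ near the origin, and set
\begin{equation}\label{def:sharp}
\bB^\sharp:=\nabla\times\big(\psi(x)(x_2x_3,-x_1x_3,0)\big).
\end{equation}
Then $\bB^\sharp=(x_1,x_2,-2x_3)$ near the origin, so $(0,c\bB^\sharp)\in\CO_s$ when $2hsc>\nu$.

\begin{thm}\label{thm:2}
Let $\alpha=1/2$ and $s>5/2$.
\begin{enumerate}[$(1)$]
\item Let $\bU_*\in\CH^s$ satisfy $hs\lambda(\bB_*)\geq\nu$. For any $\delta,T,M>0$, there is a divergence-free datum $\bU_0\in C_c^\infty$ with $\|\bU_0-\bU_*\|_{H^s}<\delta$ for which \eqref{eq:H} has no solution with $\|\bU\|_{L^\infty(0,T;H^s)}\leq M$.
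\item The data with $hs\lambda(\bB_0)\geq\nu$ that have a solution in $L^\infty(0,T;H^s)$ for some $T>0$ form a meagre subset of $\CH^s$. In particular, for all data in a dense $G_\delta$ subset of $\CO_s$, there is no such solution for any $T>0$.
\end{enumerate}
\end{thm}

\begin{cor}
Let $\alpha=1/2$ and $s>5/2$. Then \eqref{eq:H} is well-posed in $H^s$ near $\bU_*\in\CH^s$ if and only if \eqref{cdt:main} holds.
\end{cor}

Some comments on these results are in order.
\begin{itemize}
\item Condition \eqref{cdt:main} does not restrict $\bu_*$, and it allows arbitrarily large $\bB_*$. For example, let $\bB_*=f(x_1^2+x_2^2,x_3)(-x_2,x_1,0)$ with $f\in C_c^\infty$. Then $D\Phi_\theta$ grows at most linearly, so $\lambda(\bB_*)=0$. Theorem \ref{thm:1} thus covers a full neighbourhood of $\bB_*$, with no symmetry, for every $s>5/2$ and every $\nu>0$. Fields of this type are the ones that cause ill-posedness in \cite{JO2}.

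\item Higher regularity is harder to keep. Take $c>0$ with $3hc\lambda(\bB^\sharp)<\nu$, and then $s$ with $2hsc>\nu$. All data in an $H^s$ neighbourhood of $(0,c\bB^\sharp)$ have a unique solution in $C([0,T];H^3)$. For generic such data, this solution leaves $L^\infty_tH^s$ instantly, in spite of the diffusion.

\item The non-existence statement concerns generic $H^s$ data. We do not decide whether there is a datum in $C_c^\infty$ without any smooth solution.
\end{itemize}

The proof of Theorem \ref{thm:2} also applies below the critical exponent, including the non-resistive case $\alpha=\nu=0$.

\begin{thm}\label{thm:3}
Let $0\leq\alpha<1/2$ and $s>7/2-2\alpha$. For all data in a dense $G_\delta$ subset of $\CH^s$, the system \eqref{eq:H} has no solution in $L^\infty(0,T;H^s)$ for any $T>0$.
\end{thm}

This extends the non-existence of $H^s$ solutions in \cite{JO2} from particular data to generic data, and from $\nu=0$ to every $\alpha<1/2$. All three theorems also hold for the electron MHD equation, which is the second equation of \eqref{eq:H} with $\bu=0$. One only has to delete the velocity from the proofs.

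\subsection{Main idea}
Our proofs share a cancellation with the method of \cite{TTZ} in $L^2$ based spaces, which builds on \cite{DT}. The operator
\[
L_\bB\bb:=\nabla\times\big((\nabla\times\bb)\times\bB\big)
\]
satisfies the cancellation
\begin{equation}\label{eq:cancel}
\re(L_\bB\bb,\bb)_{L^2}=0\quad\text{for \emph{every} field }\bb.
\end{equation}
One may therefore run the energy method on a well-chosen auxiliary unknown, and only a commutator is left for the diffusion to absorb. In \cite{DT,TTZ}, the unknowns are the dyadic blocks of the electron velocity $\bu-h\nabla\times\bB$. Dyadic commutators are also the main tool in \cite{CWW}. When $\alpha=1/2$, the commutator is as strong as the diffusion, so we must choose the unknown that makes it as small as possible.

\begin{itemize}
\item For Theorem \ref{thm:1}, the auxiliary unknown is $Q\bU$, where $Q$ has the scalar symbol $m^s$ with
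\[
m^4=g^2+K^2p^2,\qquad p(x,\xi)=(\bB(x)\cdot\xi)|\xi|.
\]
Here $g$ is a metric adapted to the field lines, and $p$ is the symbol of the whistler waves, which is central in \cite{JO1,JO3}. Including $p^2$ amounts to adding the Hall term to the list of unknowns, and it costs no commutator at leading order. For large $K$, only the region where $\bB\cdot\xi$ nearly vanishes matters. There the waves follow the field lines, and the commutator is at most about $hs\lambda(\bB)|\xi|$.

\item For Theorems \ref{thm:2} and \ref{thm:3}, we assume a uniform $H^s$ bound for an open set of data, and we compare two solutions whose data differ by a wave packet. Their difference $\bb$ is controlled in $L^2$ by \eqref{eq:cancel}. The auxiliary unknown $L_\bB\bb$ separates the two circular polarizations, and a version of $\bu+h^{-1}{\rm curl}^{-1}\bB$ removes the coupling with the fluid. This lets us follow the energy of $\bb$ in phase space, which gives an upper bound for $\lambda(\bB)$. Non-existence then follows from Baire's theorem.
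\end{itemize}

Several ingredients are classical elsewhere. Adapted metrics and weights averaged along a flow come from hyperbolic dynamics \cite{Ma,FS}. Lyapunov exponents are known to govern the essential spectrum of the linearized Euler equations \cite{Vi,SL}. The field $\bB+h\nabla\times\bu$ is the usual generalized vorticity of Hall-MHD (see \cite{Tu}). The continuity of the solution map is obtained by the method of Bona-Smith \cite{BS}.

\section{Toolbox in analysis}
We write $(\cdot,\cdot)$ for the complex inner product of $L^2(\R^3)$, and $\|\cdot\|$ for the norm of $L^2$ or of an operator on $L^2$. We set $\|f\|_{H^s}:=\|(1-\Delta)^{s/2}f\|$, $\|f\|_\Lip:=\|f\|_{W^{1,\infty}}$ and $H^\infty:=\bigcap_sH^s$. The Leray projector is $\BP=\Pi(D)$, where $\Pi(\xi)$ is the orthogonal projection onto $\xi^\perp$. The Poisson bracket and the Hamilton field are given by
\[
\{p,a\}=H_pa:=\nabla_\xi p\cdot\nabla_xa-\nabla_xp\cdot\nabla_\xi a.
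\]

\subsection{Pseudodifferential operators}
Let $S^r$ be the class of scalar or matrix symbols with $|\pd_x^k\pd_\xi^lq|\leq C_{k,l}(1+|\xi|)^{r-|l|}$. Besides the usual calculus, we use the G\aa rding inequality and Taylor's form of the Kato-Ponce estimate (see \cite[Sections 0.7 and 3.6]{Ta}).

\begin{prop}\label{prop:pdo}
\begin{enumerate}[$(1)$]
\item Let $r,c>0$, and let $q\in S^{2r}$ satisfy $\frac12(q+q^*)\geq2c|\xi|^{2r}I$ for large $|\xi|$. Then
\[
\re(q(x,D)f,f)\geq c\|f\|_{H^r}^2-C\|f\|^2.
\]
\item Let $Q=q(x,D)$ with a scalar symbol $q\in S^r$, where $r>0$. For $\sigma\geq0$,
\begin{equation}\label{es:KP}
\|Q(fg)-fQg\|_{H^\sigma}\lesssim\|f\|_\Lip\|g\|_{H^{r+\sigma-1}}+\|f\|_{H^{r+\sigma}}\|g\|_{L^\infty}.
\end{equation}
\end{enumerate}
\end{prop}

For $0<\ep\leq1$, put $\Op_\ep(a):=a(x,\ep D)$. We call a family $A=\Op_\ep(a_\ep)$ \emph{admissible} if the matrix symbols $a_\ep$ are bounded in the Schwartz class $\mathcal S(\R^6)$. We say that $A$ \emph{has symbol} $a$ if $\ep^{-1}(A-\Op_\ep(a))$ is also admissible. The following facts belong to the standard semiclassical calculus (see \cite[Chapters 4 and 13]{Zw}).

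\begin{prop}\label{prop:sc}
Let $q\in S^r$ for some $r$.
\begin{enumerate}[$(1)$]
\item Admissibility is preserved by taking adjoints, and by composing with $\Op_\ep(q)$ on either side. Under composition, the symbols multiply.
\item If $a\in\mathcal S(\R^6)$ is scalar, then $\frac i\ep[\Op_\ep(q),\Op_\ep(a)]$ is admissible with symbol $\{q,a\}$. Moreover, $\limsup_{\ep\to0}\|\Op_\ep(a)\|\leq\sup|a|$.
\end{enumerate}
\end{prop}

The kernel of an admissible family is bounded by $C\ep^{-3}(1+|x-y|/\ep)^{-5}$. Hence Schur's test and interpolation give, for $0\leq\beta\leq1$ and $0<\gamma\leq1$,
\begin{equation}\label{es:schur}
\|A\|_{L^2\to H^\beta}\lesssim\ep^{-\beta},\qquad \|[f,A]\|\lesssim\ep^\gamma\|f\|_{C^{0,\gamma}}.
\end{equation}

\begin{lem}\label{lem:proj}
Let $A$ be admissible with symbol $a\in C_c^\infty(\R^3\times(\R^3\setminus\{0\}))$, and let $0\leq\sigma\leq1$. If $\dv\bb=0$, then both $(A(\ep\Lambda)^\sigma\bb,\bb)$ and $((\ep\Lambda)^\sigma A\bb,\bb)$ are equal to
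\[
\big(\Op_\ep(|\xi|^\sigma\Pi a\Pi)\bb,\bb\big)+O(\ep)\|\bb\|^2.
\]
\end{lem}
\begin{proof}
Take $\chi\in C_c^\infty(\R^3\setminus\{0\})$ with $\chi(\xi)a=a$. Then $A-\chi(\ep D)A\chi(\ep D)$ is $\ep$ times an admissible family. Its product with $(\ep\Lambda)^\sigma$ on either side is thus $O(\ep)$ on $L^2$. Since $\chi(\ep D)\bb=(\chi\Pi)(\ep D)\bb$, and since $\chi\Pi$ and $|\xi|^\sigma\chi\Pi$ are smooth, the claim follows from Proposition \ref{prop:sc}.
\end{proof}

\subsection{The Hall operator}
For $\xi\neq0$, let $\Sigma(\xi)$ be the Hermitian matrix given by $\Sigma(\xi)\be:=i|\xi|^{-1}\xi\times\be$. We have $\Sigma^2=\Pi$ and $\Sigma\Pi=\Pi\Sigma=\Sigma$. Thus
\[
\Pi_\pm:=\tfrac12(\Pi\pm\Sigma)
\]
are orthogonal projections of rank one. For a vector field $\bw$, we put $p_\bw(x,\xi):=(\bw(x)\cdot\xi)|\xi|$.

\begin{lem}\label{lem:hall}
Let $\bw\in W^{1,\infty}$ be real and divergence-free, and let $Z_k:=\pd_k\nabla\times$. Then $L_\bw$ is skew-symmetric, and
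\begin{equation}\label{eq:Lforms}
L_\bw\bb=\sum_kw_kZ_k\bb-(D\bw)\nabla\times\bb=\sum_kZ_k(w_k\bb)+\nabla\times(D\bw^\top\bb).
\end{equation}
Its principal symbol is $ip_\bw\Sigma$. For every scalar function $a(x,\xi)$,
\begin{equation}\label{eq:bracket}
\Pi\{p_\bw\Sigma,a\}\Pi=\{p_\bw,a\}\Sigma.
\end{equation}
\end{lem}
\begin{proof}
Skew-symmetry follows from $(L_\bw\bb,\bb')=((\nabla\times\bb)\times\bw,\nabla\times\bb')$. The first formula in \eqref{eq:Lforms} is the expansion of the curl of a cross product, and it gives the principal symbol. The second one follows from
\[
(\nabla\times\bb)\times\bw=\bw\cdot\nabla\bb+D\bw^\top\bb-\nabla(\bw\cdot\bb).
\]
Finally, $\pd_{\xi_k}(\xi/|\xi|)$ is orthogonal to $\xi$, and three vectors in $\xi^\perp$ have zero triple product. Hence $\Pi(\pd_{\xi_k}\Sigma)\Pi=0$, which gives \eqref{eq:bracket}.
\end{proof}

\subsection{Solutions and the notion of well-posedness}
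From now on, we assume
\begin{equation}\label{cdt:s}
0\leq\alpha\leq1/2,\qquad s>7/2-2\alpha.
\end{equation}
In particular $s>5/2$. Let $\bU\in L^\infty(0,T;\CH^s)$ solve the equations in \eqref{eq:H} in the sense of distributions, with the pressure eliminated by $\BP$. Then $\pd_t\bU\in L^\infty(0,T;H^{s-2})$. So $\bU$ is Lipschitz in time with values in $L^2$, and weakly continuous with values in $H^s$. If $\|\bU\|_{L^\infty(0,T;H^s)}\leq M$, interpolation gives
\begin{equation}\label{es:holder}
\|\bU(t)-\bU(0)\|_\Lip\leq C(M)\,t^{\gamma_0}\quad\text{for some }\gamma_0=\gamma_0(s)>0.
\end{equation}

\begin{dfn}\label{def:wp}
A \emph{solution} is a function $\bU$ as above with $\bU(0)=\bU_0$. Let $\CF_s(T,M)$ be the set of $\bU_0\in\CH^s$ that have a solution with $\|\bU\|_{L^\infty(0,T;H^s)}\leq M$. We say that \eqref{eq:H} is \emph{well-posed in $H^s$ near $\bU_*$} if there are $T,M>0$ and a neighbourhood $\CU$ of $\bU_*$ in $\CH^s$ such that
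\begin{enumerate}[(i)]
\item $\CU\subset\CF_s(T,M)$;
\item for data in $\CU$, the solution is unique in $L^\infty(0,T;H^s)$;
\item the solution map is continuous from $\CU$ to $C([0,T];H^s)$.
\end{enumerate}
\end{dfn}

Let $\bU^0,\bU^1$ be two solutions, and let $\bv:=\bu^0-h\nabla\times\bB^0$ be the electron velocity of $\bU^0$. The difference $(\bz,\bb):=\bU^1-\bU^0$ solves the linear system
\begin{equation}\label{eq:diff}
\left\{\begin{aligned}
&\pd_t\bz-\mu\Delta\bz+\BP(\bu^1\cdot\nabla\bz+\bz\cdot\nabla\bu^0)=\BP(\bB^1\cdot\nabla\bb+\bb\cdot\nabla\bB^0),\\
&\pd_t\bb+\nu\Lambda^{2\alpha}\bb+hL_{\bB^1}\bb+\bv\cdot\nabla\bb=\bb\cdot\nabla\bv+\bB^1\cdot\nabla\bz-\bz\cdot\nabla\bB^1.
\end{aligned}\right.
\end{equation}
Fix $\beta:=0$ if $\alpha=0$. Otherwise fix $\beta\in[0,\alpha)$ with $s>7/2-2\beta$. The embeddings $H^{s-2}\hookrightarrow L^{3/(2\beta)}$ and $H^\beta\hookrightarrow L^{6/(3-2\beta)}$ give
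\begin{equation}\label{es:tri}
|(\bb\cdot\nabla\bv,\bb')|\lesssim\|\bv\|_{H^{s-1}}\|\bb\|_{H^\beta}\|\bb'\|_{H^\beta}.
\end{equation}

\begin{lem}\label{lem:stab}
Assume \eqref{cdt:s}. If $\bU^0$ and $\bU^1$ are bounded by $M$ in $L^\infty(0,T;H^s)$, then
\begin{equation}\label{es:stab}
\sup_{0\leq t\leq T}\|(\bz,\bb)(t)\|^2+\int_0^T\|\bb\|_{H^\alpha}^2\,dt\leq C(M,T)\|(\bz,\bb)(0)\|^2.
\end{equation}
In particular, solutions are unique, and $\CF_s(T,M)$ is closed in $\CH^s$.
\end{lem}
\begin{proof}
Take the inner product of \eqref{eq:diff} with $(\bz,\bb)$. The transport terms and the Hall term vanish, and the two terms with $\bB^1\cdot\nabla$ cancel. By \eqref{es:tri},
\[
\frac12\frac d{dt}\|(\bz,\bb)\|^2+\nu\|\Lambda^\alpha\bb\|^2\leq C(M)\big(\|\bz\|^2+\|\bb\|_{H^\beta}^2\big).
\]
Interpolation and Gronwall's lemma give \eqref{es:stab}. If a sequence in $\CF_s(T,M)$ converges, then its solutions converge in $C([0,T];L^2)$, and hence in $C([0,T];H^\sigma)$ for all $\sigma<s$. The limit is a solution bounded by $M$.
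\end{proof}

\section{Well-posedness issue below the threshold}
This section contains the proof of Theorem \ref{thm:1}, so $\alpha=1/2$. Given a field $\bB$ with flow $\Phi_\theta$, we set
\[
N_\theta(x):=D\Phi_\theta(x)^{-\top},\qquad\Psi_\theta(x,\xi):=\big(\Phi_\theta(x),N_\theta(x)\xi\big).
\]
Then $\Psi_\theta$ is the Hamilton flow of the function $\bB(x)\cdot\xi$, and it preserves this function. Note also that $\|N_\theta\|_{L^\infty}=\|D\Phi_{-\theta}\|_{L^\infty}$.

\subsection{A weight adapted to the field lines}

\begin{lem}\label{lem:weight}
Let $\bB_*\in H^s$ be divergence-free with $s>5/2$, and let $\lambda'>\lambda(\bB_*)$. There exist $\delta_0>0$ and a function $m(x,\xi)$ with the following properties.
\begin{enumerate}[$(1)$]
\item $m$ is smooth for $\xi\neq0$ and positively homogeneous of degree one in $\xi$. All its derivatives are bounded on $\{|\xi|=1\}$, and $m\gtrsim|\xi|$.
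\item Every $C^1$ field $\bB$ with $\|\bB-\bB_*\|_\Lip\leq\delta_0$ satisfies
\begin{equation}\label{es:weight}
|\{p_\bB,m\}|\leq\lambda'|\xi|\,m.
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Fix $\lambda(\bB_*)<\lambda_0<\lambda_1<\lambda_2<\lambda'$. For the flow of $\bB_*$ we have $|N_\theta|\lesssim e^{\lambda_0|\theta|}$. Since $D\bB_*$ is bounded and uniformly continuous, the matrix
\[
G_0(x):=\int_\R e^{-2\lambda_1|\theta|}N_\theta(x)^\top N_\theta(x)\,d\theta
\]
is bounded, uniformly continuous and uniformly positive definite. The group property gives
\[
N_\sigma(x)^\top G_0(\Phi_\sigma(x))N_\sigma(x)=\int_\R e^{-2\lambda_1|\theta-\sigma|}N_\theta(x)^\top N_\theta(x)\,d\theta.
\]
For a matrix function $G$, write $Y[G]:=\bB_*\cdot\nabla G-(D\bB_*)G-G(D\bB_*)^\top$. Differentiating the last identity at $\sigma=0$, we obtain
\begin{equation}\label{es:Y}
-2\lambda_1G_0\leq Y[G_0]\leq2\lambda_1G_0.
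\end{equation}
Here $\bB_*\cdot\nabla G_0$ is the derivative along the flow. As the flow preserves volume, it equals the distribution $\sum_k\pd_k(B_{*,k}G_0)$.

Let $\rho_\eta\geq0$ be a standard mollifier, and put $G:=\rho_\eta*G_0$. Since $\dv\bB_*=0$, the value of $\bB_*\cdot\nabla G-\rho_\eta*(\bB_*\cdot\nabla G_0)$ at $x$ is
\[
\int\big(\bB_*(x)-\bB_*(y)\big)\cdot\nabla\rho_\eta(x-y)\,\big(G_0(y)-G_0(x)\big)\,dy.
\]
This tends to zero uniformly as $\eta\to0$. By the uniform continuity of $D\bB_*$, so does $Y[G]-\rho_\eta*Y[G_0]$. Set $g(x,\xi):=\xi\cdot G(x)\xi$, so that $\{\bB_*\cdot\xi,g\}=\xi\cdot Y[G]\xi$. By \eqref{es:Y}, we can fix $\eta$ so small that
\[
|\{\bB_*\cdot\xi,g\}|\leq2\lambda_2\,g.
\]

Now let $p_*:=p_{\bB_*}$. From $\{p_*,g\}=|\xi|\{\bB_*\cdot\xi,g\}+(\bB_*\cdot\xi)\{|\xi|,g\}$ we get
\[
|\{p_*,g\}|\leq|\xi|\big(2\lambda_2g+C_0|p_*|\big)
\]
for some constant $C_0$. Choose $K>0$ with $4\lambda_2+C_0/K<4\lambda'$. Since $\{p_*,p_*^2\}=0$,
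\[
|\{p_*,g^2+K^2p_*^2\}|\leq|\xi|\big(4\lambda_2g^2+2C_0g|p_*|\big)\leq(4\lambda_2+C_0/K)\,|\xi|\,(g^2+K^2p_*^2).
\]
Hence the inequality
\[
|\{p_\bB,g^2+K^2p_{\bB'}^2\}|\leq4\lambda'|\xi|\,(g^2+K^2p_{\bB'}^2)
\]
holds for $\bB=\bB'=\bB_*$ with a margin $c|\xi|^5$, $c>0$. It involves only $\bB$, $\bB'$ and their first derivatives. So it remains true when both fields are within some $\delta_0>0$ of $\bB_*$ in $W^{1,\infty}$. We fix such a field $\bB'\in H^\infty$ and take $m:=(g^2+K^2p_{\bB'}^2)^{1/4}$.
\end{proof}

\subsection{Estimate of the Hall term}
By \eqref{cdt:main}, we can fix $\lambda'>\lambda(\bB_*)$ and $s_1>s$ with $hs_1\lambda'<\nu$. Let $m$ be given by Lemma \ref{lem:weight}, and let $\chi_0\in C_c^\infty(\R^3)$ be equal to $1$ near the origin. For $r\in\{s,s_1\}$, we define
\[
Q:=\big((1-\chi_0(\xi))m^r\big)(x,D),\qquad R:=Q^*Q,\qquad E_r(\bU):=\|Q\bU\|^2+\|\bU\|^2.
\]
The operator $Q$ is scalar and elliptic, so $E_r(\bU)$ is equivalent to $\|\bU\|_{H^r}^2$.

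\begin{prop}\label{prop:hall}
There exist $\delta_1,c,C>0$ such that, for $r\in\{s,s_1\}$ and every real divergence-free $\bB\in H^\infty$ with $\|\bB-\bB_*\|_\Lip\leq\delta_1$,
\[
\re(\nu\Lambda\bB+hL_\bB\bB,R\bB)\geq c\|\bB\|_{H^{r+1/2}}^2-C\big(1+\|\bB\|_{H^r}^2\big).
\]
\end{prop}
\begin{proof}
\textbf{Step 1: The cubic term.} Let $\bw\in H^\infty$ be real, and put $\bj:=\nabla\times\bw$. Then
\[
(L_\bw\bw,R\bw)=\big(\bj\times\bw,[\nabla\times,R]\bw\big)+\big(Q(\bj\times\bw)-(Q\bj)\times\bw,Q\bj\big)+\big((Q\bj)\times\bw,Q\bj\big).
\]
The last term has zero real part. The usual product estimate and \eqref{es:KP} with $\sigma=1/2$ give
\[
\|\bj\times\bw\|_{H^{r-1/2}}+\|Q(\bj\times\bw)-(Q\bj)\times\bw\|_{H^{1/2}}\lesssim\|\bw\|_\Lip\|\bw\|_{H^{r+1/2}}.
\]
As $R$ is scalar, $[\nabla\times,R]$ has order $2r$. Thus
\[
\|[\nabla\times,R]\bw\|_{H^{1/2-r}}+\|Q\bj\|_{H^{-1/2}}\lesssim\|\bw\|_{H^{r+1/2}}.
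\]
We conclude that, with $C_1$ depending only on $Q$,
\begin{equation}\label{es:cubic}
|\re(L_\bw\bw,R\bw)|\leq C_1\|\bw\|_\Lip\|\bw\|_{H^{r+1/2}}^2.
\end{equation}

\textbf{Step 2: A smooth coefficient.} Let $\oB\in H^\infty$ be real and divergence-free, with $\|\oB-\bB_*\|_\Lip\leq\delta_0$. By skew-symmetry,
\[
\re(\nu\Lambda\bB+hL_{\oB}\bB,R\bB)=\nu\,\re(R\Lambda\bB,\bB)+\frac h2\big([R,L_{\oB}]\bB,\bB\big).
\]
The commutator has order $2r+1$ and principal symbol $-\{p_{\oB}\Sigma,m^{2r}\}$. In both entries of the last inner product, we insert $\bB=((1-\chi_0)\Pi)(D)\bB+\chi_0(D)\bB$. We also remove the low frequencies of $\Lambda$. By \eqref{eq:bracket}, the right-hand side becomes $\re(q(x,D)\bB,\bB)+O(\|\bB\|_{H^r}^2)$, where for large $|\xi|$
\[
q=\nu|\xi|m^{2r}I-hr\,m^{2r-1}\{p_{\oB},m\}\Sigma.
\]
By \eqref{es:weight}, $q\geq(\nu-hr\lambda')|\xi|m^{2r}I$. So the G\aa rding inequality yields
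\begin{equation}\label{es:linear}
\re(\nu\Lambda\bB+hL_{\oB}\bB,R\bB)\geq c_1\|\bB\|_{H^{r+1/2}}^2-C(\oB)\|\bB\|_{H^r}^2,
\end{equation}
where $c_1>0$ does \emph{not} depend on $\oB$.

\textbf{Step 3: Conclusion.} Choose $\delta_1\leq\delta_0$ with $8hC_1\delta_1\leq c_1$ for both values of $r$. Then fix $\oB$ as in Step 2 with $\|\oB-\bB_*\|_\Lip\leq\delta_1$. The field $\bw:=\bB-\oB$ satisfies $\|\bw\|_\Lip\leq2\delta_1$, and
\[
(L_\bB\bB,R\bB)=(L_{\oB}\bB,R\bB)+(L_\bw\bw,R\bw)+(L_\bw\oB,R\bw)+(L_\bw\bB,R\oB).
\]
The first term is covered by \eqref{es:linear}. By \eqref{es:cubic},
\[
h|\re(L_\bw\bw,R\bw)|\leq\frac{c_1}2\|\bB\|_{H^{r+1/2}}^2+C.
\]
With $\oJ:=\nabla\times\oB$, we have $L_\bw\oB=\bw\cdot\nabla\oJ-\oJ\cdot\nabla\bw$. Since $2\re(\oJ\cdot\nabla\bw,R\bw)=([R,\oJ\cdot\nabla]\bw,\bw)$, the real part of the third term is $O(\|\bw\|_{H^r}^2)$. The fourth term equals $((\nabla\times\bB)\times\bw,\nabla\times R\oB)=O(\|\bB\|_{H^1})$. This proves the proposition.
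\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}
We consider data in the open set
\[
\CU:=\big\{\bU_0\in\CH^s:\ \|\bU_0\|_{H^s}<\|\bU_*\|_{H^s}+1,\ \|\bB_0-\bB_*\|_\Lip<\delta_1/2\big\}.
\]

\textbf{Step 1: Approximate solutions.} For $0<\kappa\leq1$, add $\kappa\Delta^2\bu$ and $\kappa\Delta^2\bB$ to the left-hand sides of \eqref{eq:H}. The other spatial terms define a map from $\CH^s$ to $\CH^{s-2}$ that is Lipschitz on bounded sets, and
\[
\|e^{-\kappa t\Delta^2}\|_{H^{s-2}\to H^s}\lesssim1+(\kappa t)^{-1/2}.
\]
The contraction principle therefore gives a solution $\bU=\bU^\kappa$, continuous in $H^s$, which exists as long as its $H^s$ norm is bounded. It belongs to $H^\infty$ for $t>0$. It is continuous in $H^{s_1}$ up to $t=0$ if $\bU_0\in H^{s_1}$.
\medskip

\textbf{Step 2: Uniform estimates.} The norm $\|\bU\|$ is non-increasing. Next we apply $Q$ to the equations and take the real part of the inner product with $Q\bU$. For $\Bf,\Bf'\in\{\bu,\bB\}$, \eqref{es:KP} gives
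\[
\|Q(\Bf\cdot\nabla\Bf')-\Bf\cdot\nabla Q\Bf'\|\leq\sum_k\big(\|[Q,f_k]\pd_k\Bf'\|+\|f_k[Q,\pd_k]\Bf'\|\big)\lesssim\|\bU\|_\Lip\|\bU\|_{H^r}.
\]
The remaining first-order terms cancel, because
\[
\re(\bu\cdot\nabla Q\bU,Q\bU)=0,\qquad\re\big[(\bB\cdot\nabla Q\bB,Q\bu)+(\bB\cdot\nabla Q\bu,Q\bB)\big]=0.
\]
The total pressure $\mathfrak q:=\mathfrak p+|\bB|^2/2$ satisfies $\nabla\mathfrak q=(I-\BP)(\bB\cdot\nabla\bB-\bu\cdot\nabla\bu)$ and $\Delta\mathfrak q={\rm tr}\,((D\bB)^2-(D\bu)^2)$. Hence
\[
\|Q\nabla\mathfrak q\|\lesssim\|\nabla\mathfrak q\|+\|\Delta\mathfrak q\|_{H^{r-1}}\lesssim\|\bU\|_\Lip\|\bU\|_{H^r}.
\]
By the G\aa rding inequality, $\re(-R\Delta\bu,\bu)$ and $\re(R\Delta^2\bU,\bU)$ are at least $-C\|\bU\|^2$. Together with Proposition \ref{prop:hall}, this gives, for $r\in\{s,s_1\}$ and uniformly in $\kappa$,
\begin{equation}\label{es:energy}
\frac d{dt}E_r(\bU)+c\|\bB\|_{H^{r+1/2}}^2\leq C\big(1+\|\bU\|_\Lip\big)\big(1+E_r(\bU)\big)
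\end{equation}
as long as $\|\bB(t)-\bB_*\|_\Lip\leq\delta_1$.

Take $r=s$. There are $T_1,M>0$, independent of $\kappa$ and of $\bU_0\in\CU$, such that $\|\bU(t)\|_{H^s}\leq M$ for $t\leq T_1$ as long as this condition holds. On the same interval we have $\|\pd_t\bU\|_{H^{s-4}}\leq C(M)$. By interpolation, there is a uniform $T\in(0,T_1]$ such that $\|\bB(t)-\bB_0\|_\Lip\leq\delta_1/4$ there for $t\leq T$. A continuity argument now shows that $\bU^\kappa$ exists on $[0,T]$ and satisfies \eqref{es:energy} on $[0,T]$. Therefore
\begin{equation}\label{es:uniform}
\|\bU\|_{L^\infty_TH^s}\leq M,\qquad\|\bB\|_{L^2_TH^{s+1/2}}\leq C,\qquad\|\bU\|_{L^\infty_TH^{s_1}}\leq C\big(1+\|\bU_0\|_{H^{s_1}}\big),
\end{equation}
where the last bound applies if $\bU_0\in\CU\cap H^{s_1}$.
\medskip

\textbf{Step 3: Existence and uniqueness.} By the Arzel\`a-Ascoli theorem, a subsequence of $\bU^\kappa$ converges in $C([0,T];H^2_{\rm loc})$ as $\kappa\to0$. The limit solves \eqref{eq:H} and satisfies \eqref{es:uniform}. It is unique by Lemma \ref{lem:stab}.
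\medskip

\textbf{Step 4: Continuity.} Let $\mathcal C\subset\CU$ be compact in $\CH^s$, and let $\BE_j$ be the Fourier cut-off to $\{|\xi|\leq2^j\}$. For large $j$ we have $\BE_j\mathcal C\subset\CU$. Let $\bU$ and $\bU^{(j)}$ be the solutions with data $\bU_0\in\mathcal C$ and $\BE_j\bU_0$. By \eqref{es:stab} and \eqref{es:uniform},
\[
2^{js}\|(I-\BE_j)\bU(t)\|\leq2^{js}\|\bU(t)-\bU^{(j)}(t)\|+2^{j(s-s_1)}\|\bU^{(j)}(t)\|_{H^{s_1}}\lesssim d_j,
\]
where $d_j:=2^{js}\|(I-\BE_j)\bU_0\|+2^{j(s-s_1)}(1+\|\BE_j\bU_0\|_{H^{s_1}})$. Summing geometric series, we get for large $k$
\begin{align*}
\sup_{t\leq T}\|(I-\BE_k)\bU(t)\|_{H^s}^2&\lesssim\sum_{j\geq k}d_j^2\\
&\lesssim2^{2k(s-s_1)}+\int\min\{1,2^{-k}\langle\xi\rangle\}^{2(s_1-s)}\langle\xi\rangle^{2s}|\widehat{\bU}_0(\xi)|^2\,d\xi,
\end{align*}
with $\langle\xi\rangle:=(1+|\xi|^2)^{1/2}$. This tends to zero as $k\to\infty$, uniformly on $\mathcal C$. By \eqref{es:stab}, each map $\bU_0\mapsto\BE_k\bU$ is continuous into $C([0,T];H^s)$. Hence the solution map is continuous into $C([0,T];H^s)$ on every compact subset of $\CU$, and so on $\CU$. Theorem \ref{thm:1} is proved. \qed

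\section{Ill-posedness issue}
In this section we assume \eqref{cdt:s}, and we prove Theorems \ref{thm:2} and \ref{thm:3}. Put
\[
\nu_*:=\nu\quad\text{if }\alpha=1/2,\qquad\nu_*:=0\quad\text{if }\alpha<1/2.
\]
Both theorems follow from one necessary condition.

\begin{thm}\label{thm:nec}
If $(\bu_*,\bB_*)$ is an interior point of $\CF_s(T,M)$ in $\CH^s$, then $hs\lambda(\bB_*)\leq\nu_*$.
\end{thm}

\subsection{A bound along the bicharacteristics}

\begin{prop}\label{prop:ray}
Let $\oU=(\overline\bu,\oB)\in\CH^s$ with $\oB\in H^\infty$, and let $p:=p_{\oB}$. Suppose that the closed ball of $\CH^s$ with centre $\oU$ and radius $\delta$ lies in $\CF_s(T,M)$. Let $(x(\tau),\xi(\tau))$, $0\leq\tau\leq\tau_0$, be an integral curve of $\pm hH_p$ in $\{\xi\neq0\}$ with $|\xi(0)|=1$. Then
\begin{equation}\label{es:ray}
|\xi(\tau_0)|^s\exp\Big(-\nu_*\int_0^{\tau_0}|\xi(\tau)|\,d\tau\Big)\leq\frac{4M}\delta.
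\end{equation}
\end{prop}
\begin{proof}
Let $(x_0,\xi_0)$ be the initial point. If $p$ vanishes near this point, then the curve is constant, and \eqref{es:ray} holds because $\delta\leq M$. Otherwise $(x_0,\xi_0)$ is a limit of points with $p\neq0$ and $|\xi|=1$. By continuous dependence on the initial point, we may thus assume $p(x_0,\xi_0)\neq0$. Below, the constants may depend on everything except $\ep$ and $t$.
\medskip

\textbf{Step 1: The observable.} Let $V$ be a small neighbourhood of $(x_0,\xi_0)$ on which $p\neq0$, $\xi\neq-\xi_0$, and the flow of $\pm hH_p$ exists up to time $\tau_0$. Take $a_0\in C_c^\infty(V)$ with $0\leq a_0\leq1$ and $a_0=1$ near $(x_0,\xi_0)$. Let $a(\tau,x,\xi)$ solve
\begin{equation}\label{eq:a}
\pd_\tau a\pm h\{p,a\}=2\nu_*|\xi|a,\qquad a(0)=a_0,
\end{equation}
with support carried by this flow. Since $p$ is conserved, the supports of $a(\tau)$, $0\leq\tau\leq\tau_0$, stay in a compact subset of $\{p\neq0\}$. So we can define
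\[
P_\ep:=-i\ep^2L_{\oB},\qquad A(\tau):=\frac12\big(\Op_\ep(a)\pm\Op_\ep(a/p)P_\ep\big).
\]
By Lemma \ref{lem:hall}, $P_\ep=\Op_\ep(p\Sigma)+\ep\Op_\ep(q_1)$ with $q_1\in S^1$, and $p\Sigma$ is a polynomial in $\xi$. Hence $A$ is admissible with symbol $\frac a2(I\pm\Sigma)$. Since $P_\ep$ commutes with itself, the family $\ep[L_{\oB},A]=\frac i\ep[P_\ep,A]$ is admissible with symbol
\[
a_1:=\frac12\big(\{p\Sigma,a\}\pm\{p\Sigma,a/p\}\,p\Sigma\big).
\]
By \eqref{eq:bracket} and $p\{p,a/p\}=\{p,a\}$, we have
\[
\Pi\,\frac a2(I\pm\Sigma)\,\Pi=a\Pi_\pm,\qquad\Pi a_1\Pi=\frac12\{p,a\}(\Sigma\pm\Pi)=\pm\{p,a\}\Pi_\pm.
\]
We now use Lemma \ref{lem:proj}, equation \eqref{eq:a} and the identity $\ep\Lambda^{2\alpha}=\ep^{1-2\alpha}(\ep\Lambda)^{2\alpha}$. For divergence-free $\bb$, they give
\begin{equation}\label{eq:main}
\Big(\big(\pd_\tau A+\ep h[L_{\oB},A]-\ep\nu(A\Lambda^{2\alpha}+\Lambda^{2\alpha}A)\big)\bb,\bb\Big)=o(1)\|\bb\|^2
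\end{equation}
as $\ep\to0$, uniformly in $\tau$ and $\bb$.
\medskip

\textbf{Step 2: The two solutions.} Choose a unit vector $\be\in\mathbb C^3$ with $\Sigma(\xi_0)\be=\pm\be$. Choose a real $\varphi\in C_c^\infty$ with $\|\varphi\|=1$ and $a_0(\cdot,\xi_0)=1$ on its support. The field
\[
\bb_0:=\ep\,\re\nabla\times\big(\varphi\,e^{ix\cdot\xi_0/\ep}\be\big)=\pm\re\big(\varphi\,e^{ix\cdot\xi_0/\ep}\be\big)+O_{L^2}(\ep)
\]
is real and divergence-free, and $\ep^s\|\bb_0\|_{H^s}\to2^{-1/2}$. So for small $\ep$ there are solutions $\bU^0$ and $\bU^1$, bounded by $M$, with data $\oU$ and $\oU+(0,\delta\ep^s\bb_0)$. We put
\[
(\bz,\bb):=\delta^{-1}\ep^{-s}(\bU^1-\bU^0),\qquad\bw:=\bB^1-\oB,
\]
and we work on the interval $0\leq t\leq\ep\tau_0$. The pair $(\bz,\bb)$ solves \eqref{eq:diff}. By \eqref{es:stab} and \eqref{es:holder},
\begin{equation}\label{es:basic}
\begin{gathered}
\|(\bz,\bb)(t)\|^2+\int_0^{\ep\tau_0}\|\bb\|_{H^\alpha}^2\,dt\lesssim1,\qquad\ep^s\|\bb(t)\|_{H^s}\leq\frac{2M}\delta,\\
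\|\bw(t)\|_\Lip\lesssim\ep^{s-1}+\ep^{\gamma_0}.
\end{gathered}
\end{equation}

\textbf{Step 3: Decoupling of the velocity.} Let $\CK:=(1-\Delta)^{-1}\nabla\times$, and introduce the divergence-free field
\[
\by:=\bz+h^{-1}\CK\bb.
\]
With $\bF:=\bB^1\cdot\nabla\bb+\bb\cdot\nabla\bB^0$, the equation for $\bb$ can also be written as
\[
\pd_t\bb+\nu\Lambda^{2\alpha}\bb=\nabla\times(\bz\times\bB^1+\bu^0\times\bb-h\bF).
\]
We have $\CK\nabla\times\bF=\BP\bF-(1-\Delta)^{-1}\BP\bF$ and $\|\bF\|_{H^{-1}}\lesssim1$. So the term $\BP\bF$ cancels in the equation for $\by$, and since $2\alpha\leq1$,
\[
\pd_t\by=\mu\Delta\bz-\BP(\bu^1\cdot\nabla\bz)+O_{L^2}(1).
\]
Insert $\bz=\by-h^{-1}\CK\bb$, and use $\|\by\|+\|\CK\bb\|_{H^1}\lesssim1$. We get
\[
\frac12\frac d{dt}\|\by\|^2\leq-\mu\|\nabla\by\|^2+C\mu\|\nabla\by\|+C\lesssim1.
\]
As $\|\by(0)\|\lesssim\ep$, it follows that $\|\by(t)\|\lesssim\ep^{1/2}$. In particular,
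\begin{equation}\label{es:z}
\bB^1\cdot\nabla\bz-\bz\cdot\nabla\bB^1=\sum_k\pd_k(B^1_k\by)+O_{L^2}(1),\qquad\|B^1_k\by\|\lesssim\ep^{1/2}.
\end{equation}

\textbf{Step 4: An almost conserved quantity.} Set $X(t):=(A(t/\ep)\bb(t),\bb(t))$. Let $\Bf$ be the right-hand side of the second equation in \eqref{eq:diff}. The operators $L_{\bB^1}=L_{\oB}+L_\bw$ and $\bv\cdot\nabla$ are skew-symmetric. So \eqref{eq:diff} and \eqref{eq:main} give
\begin{equation}\label{eq:X}
X'=o(\ep^{-1})+h([L_\bw,A]\bb,\bb)+([\bv\cdot\nabla,A]\bb,\bb)+(\Bf,A^*\bb)+(A\bb,\Bf).
\end{equation}
We use the first formula of \eqref{eq:Lforms} in $L_\bw A$ and the second one in $AL_\bw$. This gives
\[
[L_\bw,A]\bb=\sum_k\big(w_k[Z_k,A]\bb+[w_k,AZ_k]\bb\big)-(D\bw)\nabla\times A\bb-A\nabla\times(D\bw^\top\bb).
\]
The symbol $i\xi_k|\xi|\Sigma$ of $\ep^2Z_k$ commutes with the symbol of $A$. Hence $\|[Z_k,A]\|\lesssim\ep^{-1}$. Since $\ep^2AZ_k$ is admissible, \eqref{es:schur} and \eqref{es:basic} yield
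\[
\|[L_\bw,A]\|\lesssim\ep^{-1}\|\bw\|_\Lip=o(\ep^{-1}).
\]
Next, $\bv$ is divergence-free and bounded in $H^{s-1}\hookrightarrow C^{0,\gamma}$ for some $\gamma\in(0,1)$. So
\[
\|[\bv\cdot\nabla,A]\|\leq\sum_k\big(\|v_k[\pd_k,A]\|+\|[v_k,A\pd_k]\|\big)\lesssim\ep^{\gamma-1}.
\]
Finally, \eqref{es:tri}, \eqref{es:schur} and \eqref{es:z} give
\[
|(\Bf,A^*\bb)|+|(A\bb,\Bf)|\lesssim\ep^{-\beta}\|\bb\|_{H^\beta}+\ep^{-1/2}.
\]
By \eqref{es:basic}, the integral of this expression over $[0,\ep\tau_0]$ is $O(\ep^{1/2-\beta})$, and $\beta<1/2$. Integrating \eqref{eq:X}, we conclude that
\begin{equation}\label{eq:cons}
X(\ep\tau_0)=X(0)+o(1).
\end{equation}

\textbf{Step 5: The two endpoints.} By Lemma \ref{lem:proj}, $X=(\Op_\ep(a\Pi_\pm)\bb,\bb)+O(\ep)$. Since $a_0(\cdot,-\xi_0)=0$, we have
\[
\Op_\ep(a_0\Pi_\pm)\bb_0=\pm\tfrac12\varphi\,e^{ix\cdot\xi_0/\ep}\be+O_{L^2}(\ep).
\]
Therefore $X(0)\to1/4$.

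At the final time, take $\chi\in C_c^\infty(\R^3\setminus\{0\})$ with $0\leq\chi\leq1$ and $\chi(\xi)a(\tau_0)=a(\tau_0)$. The field $\bb_1:=\chi(\ep D)(\ep\Lambda)^s\bb(\ep\tau_0)$ satisfies $\|\bb_1\|\leq2M/\delta$ by \eqref{es:basic}. By Proposition \ref{prop:sc} (1),
\[
X(\ep\tau_0)=\big(\Op_\ep(|\xi|^{-2s}a(\tau_0))\,\Pi_\pm(D)\bb_1,\bb_1\big)+O(\ep).
\]
Letting $\ep\to0$ in \eqref{eq:cons} and using Proposition \ref{prop:sc} (2), we find
\[
\frac14\leq\frac{4M^2}{\delta^2}\sup_{x,\xi}|\xi|^{-2s}a(\tau_0,x,\xi).
\]
Now let $V$ shrink to the point $(x_0,\xi_0)$. By \eqref{eq:a}, the supremum tends to
\[
|\xi(\tau_0)|^{-2s}\exp\Big(2\nu_*\int_0^{\tau_0}|\xi(\tau)|\,d\tau\Big).
\]
This proves \eqref{es:ray}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nec}}
We shall apply Proposition \ref{prop:ray} to covectors orthogonal to the field. The next lemma shows that these already determine $\lambda(\bB)$.

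\begin{lem}\label{lem:dyn}
Let $\bB\in H^s$ be divergence-free with $s>5/2$. Suppose that there are $C_2\geq1$ and $\omega\geq0$ such that
\begin{equation}\label{es:normal}
|N_\theta(x)\xi|\leq C_2e^{\omega|\theta|}|\xi|\quad\text{whenever }\theta\in\R\text{ and }\bB(x)\cdot\xi=0.
\end{equation}
Then $\lambda(\bB)\leq\omega$.
\end{lem}
\begin{proof}
Fix $\theta\neq0$, and put $\Gamma:=2C_2e^{\omega|\theta|}$. There is $\eta>0$ such that
\[
|N_\theta(x)\xi|\leq\Gamma|\xi|\quad\text{whenever }|\bB(x)\cdot\xi|\leq\eta|\xi|.
\]
For large $|x|$, this holds because $\bB$ is bounded and $D\bB$ vanishes at infinity, so that $N_\theta(x)\to I$. For bounded $x$, it follows from \eqref{es:normal} by compactness.

Let $|\xi_0|=1$ and $(x_n,\xi_n):=\Psi_{n\theta}(x_0,\xi_0)$. Then $|\bB(x_n)\cdot\xi_n|=|\bB(x_0)\cdot\xi_0|\leq\|\bB\|_{L^\infty}$. If $|\xi_n|\geq\|\bB\|_{L^\infty}/\eta$, we thus have $|\xi_{n+1}|\leq\Gamma|\xi_n|$. Otherwise $|\xi_{n+1}|\leq\|N_\theta\|_{L^\infty}\|\bB\|_{L^\infty}/\eta$. By induction,
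\[
\|D\Phi_{-n\theta}\|_{L^\infty}=\|N_{n\theta}\|_{L^\infty}\leq C_\theta\Gamma^n.
\]
Using this for both signs of $\theta$, we get $\lambda(\bB)\leq\omega+|\theta|^{-1}\log(2C_2)$. It remains to let $|\theta|\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nec}]
Suppose that the ball with centre $(\bu_*,\bB_*)$ and radius $2\delta$ lies in $\CF_s(T,M)$. Fix $\theta\in\R$, $x\in\R^3$ and a unit vector $\xi$ with $\bB_*(x)\cdot\xi=0$. Take divergence-free fields $\oB_n\in H^\infty$ with $\oB_n\to\bB_*$ in $H^s$ and $\oB_n(x)=\bB_*(x)$. They are obtained by mollifying $\bB_*$ and adding small multiples of three fixed smooth divergence-free fields whose values at $x$ span $\R^3$. For large $n$, Proposition \ref{prop:ray} applies to $(\bu_*,\oB_n)$ with the radius $\delta$.

Let $\Psi^n$ and $N^n$ be associated with $\oB_n$, and let $\pm$ be the sign of $\theta$. The curve
\[
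\big(\tilde x(\sigma),\tilde\xi(\sigma)\big):=\Psi^n_{\pm\sigma}(x,\xi),\qquad0\leq\sigma\leq|\theta|,
\]
stays in the set $\{\oB_n\cdot\xi=0\}$. On this set, the Hamilton field of $p_{\oB_n}$ is $|\xi|$ times the Hamilton field of $\oB_n\cdot\xi$. After the change of time $d\tau=d\sigma/(h|\tilde\xi|)$, the curve is therefore of the kind considered in Proposition \ref{prop:ray}, and $\int|\tilde\xi|\,d\tau=|\theta|/h$. Hence
\[
|N^n_\theta(x)\xi|^s\leq\frac{4M}\delta\,e^{\nu_*|\theta|/h}.
\]
Since $\oB_n\to\bB_*$ in $C^1$, we have $N^n_\theta(x)\to N_\theta(x)$. So $\bB_*$ satisfies \eqref{es:normal} with $C_2=(4M/\delta)^{1/s}$ and $\omega=\nu_*/(hs)$. Lemma \ref{lem:dyn} completes the proof.
\end{proof}

\subsection{Case $\alpha=1/2$: proof of Theorem \ref{thm:2}}
If $(\bu_*,\bB_*)$ is an interior point of $\CF_s(T,M)$, then so is $(\bu_*,c\bB_*)$ for some $c>1$. Theorem \ref{thm:nec} and \eqref{eq:lambda} then give $hs\lambda(\bB_*)\leq\nu/c<\nu$. Thus a datum with $hs\lambda(\bB_*)\geq\nu$ is not an interior point of any set $\CF_s(T,M)$.

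By Lemma \ref{lem:stab}, the complement of $\CF_s(T,M)$ is open. Divergence-free pairs in $C_c^\infty$ are dense in $\CH^s$, so assertion (1) follows.

Every datum that has a solution belongs to $\CF_s(1/n,n)$ for some integer $n\geq1$. If it also satisfies $hs\lambda(\bB_0)\geq\nu$, then it lies on the boundary of this closed set. Such a boundary is nowhere dense, which proves the first part of (2). All data in the open set $\CO_s$ satisfy $hs\lambda(\bB_0)>\nu$. By Baire's theorem, $\CO_s\setminus\bigcup_n\CF_s(1/n,n)$ is a dense $G_\delta$ subset of $\CO_s$. \qed

\subsection{Case $\alpha<1/2$: proof of Theorem \ref{thm:3}}
Now $\nu_*=0$. By Theorem \ref{thm:nec}, we have $\lambda(\bB_*)=0$ at every interior point of $\CF_s(T,M)$. On the other hand, the fields with $\lambda>0$ are dense. Indeed, let $\bB\in C_c^\infty$ be divergence-free, let $x_*$ lie outside its support, and let $\bB^\sharp$ be given by \eqref{def:sharp}. For $c>0$, the field $\bB+c\bB^\sharp(\cdot-x_*)$ vanishes at $x_*$, and its derivative there has the eigenvalue $-2c$. Its exponent is therefore at least $2c$.

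Hence every closed set $\CF_s(1/n,n)$ has empty interior. By Baire's theorem, the complement of their union is a dense $G_\delta$ subset of $\CH^s$. \qed

\end{document}
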